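# Refined topological recursion in arbitrary degree and genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the refined ($\beta$-deformed) topological recursion on spectral curves of any degree and genus, over any base curve, and prove that its correlators exist and are symmetric. This was previously known only for double covers of genus zero. We deduce Osuga's conjecture for hyperelliptic curves. We also prove that the recursion computes single $b$-Hurwitz numbers for generic rational weights of every degree.

## 1. Introduction

Fix $\mathfrak b\in\mathbb C$ and put $\epsilon=\mathfrak b\hbar$. Throughout, $g\in\frac12\mathbb Z_{\ge0}$ and $n\ge1$. The *level* of $(g,n)$ is $2g-2+n$, and $(g,n)$ is *stable* if its level is positive.

### Previous results

Chekhov and Eynard [CE] proposed a refined recursion for $\beta$-matrix models. Kidwai and Osuga [KO, O1] formulated it rigorously for double covers $\Sigma\to\mathbb P^1$. Existence and symmetry of the correlators were proved for $\Sigma=\mathbb P^1$, and at level one for every $\Sigma$. The general case is a conjecture of Osuga [O1], restated as [O2, Conjecture 2.4]. He observes that the Airy structure method does not apply, because the recursion does not localise at ramification points, and calls this a major open problem.

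Chidambaram, Dołęga and Osuga [CDO2] proved that the recursion computes the $b$-Hurwitz numbers of [CD] for four weights whose curves have degree two. They identify the absence of a recursion in higher degree as the obstruction to going further. Recent work [FO] still has this restriction. The "non-commutative" recursion of [CEM] is a different expansion, in which a differential operator replaces the curve.

### New results

A *refined spectral curve* consists of the following data.

* A degree-$r$ map $\pi:\Sigma\to C$ of compact connected Riemann surfaces, with a symplectic homology basis $(\mathcal A_i,\mathcal B_i)$ of $\Sigma$. We write $B$ for the normalised fundamental bidifferential and $\theta_i$ for the normalised holomorphic differentials.
* A meromorphic one-form $\omega_{0,1}$ such that $y=\omega_{0,1}/dx$ separates a generic fibre. Here $x$ is a local coordinate on $C$.
* A meromorphic one-form $\omega_{1/2,1}$ with at most simple poles.
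* A finite set $S\subset C$ containing the branch values, the images of the poles of both forms, and the points over which two values of $y$ coincide.
* For each $c\in S$, a coordinate $x$ centred at $c$ and a total order on $\pi^{-1}(c)$.

At a point $a$ of ramification index $e\ge2$, write
$$x=\zeta^e,\qquad \omega_{0,1}=f_a(x)\,dx+\zeta^{s-1}(\text{unit})\,d\zeta,\qquad e\nmid s,$$
where the Laurent polynomial $f_a$ collects the terms of lower order. The curve is *admissible* if at each such point $s=e+1$, or $s=1$, or $s<0$ and $\gcd(s,e)=1$. For example, every smooth connected Hitchin spectral curve is admissible. Other ramification types are not treated here.

**Theorem A.** *On an admissible curve, the refined loop equations of §3 have a unique solution whose stable correlators $\omega_{g,n}$ have zero $\mathcal A$-periods. These correlators are symmetric, residue-free meromorphic differentials on $\Sigma^n$. Their poles lie over $S$ and on the antidiagonals $\{\pi(p_i)=\pi(p_j),\ p_i\ne p_j\}$. They are computed by the residue recursion (11). For $\mathfrak b=0$ and $\omega_{1/2,1}=0$ this is the Bouchard–Eynard recursion [BE].*

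For the second result, let $x:\Sigma\to\mathbb P^1$ have degree two, with involution $\sigma$ and ramification set $\mathcal R$. Let $\omega_{0,1}=y\,dx$ be $\sigma$-odd, and split its unramified zeros and poles as $\mathcal P_+\sqcup\sigma\mathcal P_+$. Put $\eta^q=\int_{\sigma q}^qB$, integrating within a fundamental domain. For constants $\mu_a,c_i$, Osuga sets
$$\omega_{0,2}(p,q)=-B(p,\sigma q),\qquad \omega_{1/2,1}=\tfrac{\mathfrak b}2\Big(-d\log y+\sum_{a\in\mathcal P_+}\mu_a\eta^a+\sum_ic_i\theta_i\Big).$$
With $I=(p_2,\dots,p_n)$ and $\Lambda=\{p\}\cup I\cup\mathcal P_+$, his recursion is
$$\omega_{g,n}(p,I)=\Big(\sum_{a\in\Lambda}-\sum_{a\in\sigma\Lambda\cup\mathcal R}\Big)\operatorname*{Res}_{q=a}\frac{\eta^q(p)}{4\omega_{0,1}(q)}\mathrm{Rec}_{g,n}(q,I),\tag{1}$$
where
$$\begin{aligned}\mathrm{Rec}_{g,n}(q,I)={}&\sum^*_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\omega_{g_1}(q,I_1)\,\omega_{g_2}(q,I_2)+\sum_{p'\in I}\frac{dx(q)\,dx(p')}{(x(q)-x(p'))^2}\,\omega_g(q,I\setminus p')\\&+\omega_{g-1}(q,q,I)+\mathfrak b\,dx(q)\,d_q\frac{\omega_{g-1/2}(q,I)}{dx(q)}.\end{aligned}$$
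The star omits the terms containing $\omega_{0,1}$.

**Theorem B (Osuga's conjecture).** *Suppose that $\omega_{0,1}$ vanishes to order at most two at each point of $\mathcal R$. For $\Sigma$ of any genus, (1) defines symmetric, residue-free meromorphic differentials. The poles of $\omega_{g,n}(\cdot,I)$ lie in $\sigma I$ and at those points of $\mathcal R\cup\sigma\mathcal P_+$ where $\omega_{0,1}$ is regular. If $d\phi=\omega_{0,1}$, then*
$$\sum\operatorname*{Res}_q\phi(q)\,\omega_{g,n+1}(q,p,I)=(2-2g-n)\,\omega_{g,n}(p,I),\tag{2}$$
*where the sum runs over the poles of $\omega_{g,n+1}(\cdot,p,I)$.*

The hypothesis is needed already for $\mathfrak b=0$. On the curve $x=z^2$, $y=z^3$, the differential $\omega_{0,3}$ contains $z_1^{-2}z_2^{-3}z_3^{-3}$ but no term with $z_1^{-3}$.

For the third result, let $G=P/Q$ with $P(z)=\prod_i(P_i+z)$ and $Q(z)=\prod_j(Q_j-z)$. Put $\delta=\deg P-\deg Q-1$ and $\mathfrak b=\alpha^{-1/2}-\alpha^{1/2}$. In the normalisation of [CDO2], the $b$-Hurwitz numbers $F_{g,n}[\mu]$ are defined by
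$$\tau=\sum_\lambda\Big(\frac{\sqrt\alpha}{\hbar}\Big)^{|\lambda|}\frac{J^{(\alpha)}_\lambda(\sqrt\alpha\,\mathsf p)}{j_\lambda^{(\alpha)}}\prod_{\square\in\lambda}G(\hbar\,\tilde c(\square))=\exp\sum_{g,n,\mu}\frac{\hbar^{2g-2+n}}{n!}F_{g,n}[\mu]\prod_{i=1}^n\frac{\mathsf p_{\mu_i}}{\mu_i}.$$
Here $J^{(\alpha)}_\lambda$ is the integral Jack polynomial and $j^{(\alpha)}_\lambda$ is its squared norm. The box in column $i$ and row $j$ has $\tilde c=\sqrt\alpha(i-1)-(j-1)/\sqrt\alpha$.

**Theorem C.** *Assume that $0,-P_i,Q_j$ are pairwise distinct, and that $\sum P_i+\sum Q_j\ne0$ if $\delta=0$. Take $\Sigma=C=\mathbb P^1$ and*
$$x=\frac{G(z)}z,\qquad\omega_{0,1}=z\frac{dx}x,\qquad\omega_{1/2,1}=-\frac{\mathfrak b}2\,d\log\big(z^2x'(z)\big),\qquad\omega_{0,2}=B.$$
*Order the fibres so that $z=0$ is first in its fibre and $z=\infty$ is last in its fibre. Then for all $(g,n)$, near $z_i=0$,*
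$$\omega_{g,n}-\delta_{g,0}\delta_{n,2}\frac{dx_1dx_2}{(x_1-x_2)^2}=\sum_{\mu_i\ge1}F_{g,n}[\mu]\prod_i\frac{dx_i}{x_i^{\mu_i+1}}.$$
*The right side is rational in the $z_i$ for every rational $G$ with $G(0)\ne0,\infty$.*

The rationality statement was anticipated in [CDO2].

### Method

We use the idea by which Bouchard and Osuga [BO], following [KS, BBCCN], solve their super loop equations. Residue analysis gives uniqueness. Existence holds because the constraints have an invertible linear part and are closed under commutators, that is, they form an Airy structure.

For $\mathfrak b\neq0$, permuting the free fields no longer preserves the $\mathcal W$-algebra, so the usual twisted Fock module is unavailable. We therefore use one system of free fields for each ordering of the sheets. Closure under commutators (Lemma 4) then makes the equations locally solvable outside a set of codimension three. A Cousin problem glues the local solutions.

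## 2. Free fields

### 2.1. Cumulants

Let $U$ be a finite disjoint union of coordinate discs. A *free system* on $U$ is a family of functions $w_{g,n}^{m_1\dots m_n}(x_1,\dots,x_n)$, with $1\le m_k\le r$, that is symmetric in the pairs $(m_k,x_k)$. The functions are holomorphic on $U^n$, except that $w_{0,2}^{mm'}$ has singular part $\delta_{mm'}(x-x')^{-2}$ on the diagonal. We require the $y_m=w^m_{0,1}$ to be pairwise distinct at each point.

Regard these functions as cumulants of formal variables:
$$\kappa(J_{m_1}(x_1),\dots,J_{m_n}(x_n))=\sum_g\hbar^{2g-2+2n}w_{g,n}^{m_1\dots m_n}.$$

A *field* is a power series in $\hbar$ whose coefficients are holomorphic functions of $x$ and of finitely many $\partial^kJ_m$, defined near $J=y$. Its *classical value* is its value at $J=y$, $\hbar=0$, and $dF$ denotes its linearisation there.

Define $\kappa(F_1(x_1),\dots,F_n(x_n))=\sum_g\hbar^{2g-2+2n}\kappa_g$ by Taylor expansion at $J=y$ and the usual formula for cumulants of products. The singular part of $w_{0,2}$ is dropped when both arguments come from the same field. The symbol $\mathbf J$ will denote a list of insertions of the $J_m$.

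The result is a sum over connected bipartite graphs. White vertices carry the $F_k$, and black vertices carry $w$'s of level $\ge0$. The power of $\hbar$ is the number of edges, plus the levels of the black vertices, plus the power taken from the $F_k$. It equals $\chi+n$ for a term of level $\chi$. Except in the edgeless graph, every white vertex meets an edge. This gives the first rule below. The second follows in the same way, treating $F$ as one more elementary variable.

**(T)** For $(g,n)\ne(0,1)$, the cumulant $\kappa_g(F_1,\dots,F_n)$ equals $(dF_1\otimes\dots\otimes dF_n)\,w_{g,n}$ plus finitely many terms built from $w$'s of lower level.

**(P)** Insert $F_2,\dots,F_n$, with $n\ge2$, in a region away from $x$. Then $\kappa_g(F(x),F_2,\dots,F_n)$ equals $(dF_2\otimes\dots\otimes dF_n)\,\kappa_g(F(x),\mathbf J)$ plus further terms. In each further term $F$ occurs linearly, through one lower-level cumulant $\kappa_{g'}(F(x),\mathbf J')$ with $\mathbf J'\neq\emptyset$.

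Wick's theorem defines fields $F_{(k)}G$ by Laurent expansion in $x'-x$:
$$\exp\Big(\hbar^2\sum_{m,i,j}\partial_{x'}^i\partial_x^j\frac1{(x'-x)^2}\,\frac{\partial}{\partial J_m^{(i)}(x')}\frac{\partial}{\partial J_m^{(j)}(x)}\Big)F(x')G(x)=\sum_{k\in\mathbb Z}\frac{(F_{(k)}G)(x)}{(x'-x)^{k+1}}.$$
For any list $I$ of further insertions it gives
$$\kappa(F(x'),G(x),I)+\sum_{I_1\sqcup I_2=I}\kappa(F(x'),I_1)\,\kappa(G(x),I_2)=\sum_k\frac{\kappa((F_{(k)}G)(x),I)}{(x'-x)^{k+1}}.\tag{3}$$
The normally ordered product is $F_{(-1)}G=FG+O(\hbar^2)$.

### 2.2. The $\mathcal W$-algebra

For an interval $\beta=\{l,\dots,l+e-1\}$, put
$$L_\beta=(\epsilon\partial-J_{l+e-1})\cdots(\epsilon\partial-J_l)=\sum_{i=0}^e(-1)^iW^i_\beta\,(\epsilon\partial)^{e-i},\qquad L_\beta(\xi)=\sum_i(-1)^iW_\beta^i\,\xi^{e-i}.$$
We omit $\beta$ when it is $\{1,\dots,r\}$. Give $(J,\partial,\hbar)$ the *weights* $(1,1,0)$ and the *degrees* $(1,0,1)$. Then $W^i_\beta$ has weight $i$ and degree $i$.

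We use the following theorem [FL, AM], in its $\mathfrak{gl}_e$ form, which includes one Heisenberg factor. *At $\hbar=1$, the fields $W^1_\beta,\dots,W^e_\beta$ freely generate a vertex subalgebra of the Heisenberg algebra.* Every $\mathfrak b$ is covered, since $\pm\mathfrak b=(k+e)^{1/2}-(k+e)^{-1/2}$ for some noncritical $k$.

Let $\mathcal W_\beta$ be the $\mathbb C[\hbar]$-span of the normally ordered monomials in the $\partial^kW^i_\beta$. It is closed under all products $F_{(k)}G$, and
$$F_{(k)}G\in\hbar^2\,\mathcal W_\beta\qquad(F,G\in\mathcal W_\beta,\ k\ge0).\tag{4}$$
Indeed, the leading terms of the $\partial^kW^i_\beta$ are derivatives of elementary symmetric polynomials, and these are algebraically independent. So at $\hbar=1$, an element of degree $\le d$ in the $J$'s is a combination of ordered monomials of degree $\le d$. Each contraction lowers the degree by two, and homogeneity restores $\hbar$.

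A *block structure* on $U$ is a partition of $\{1,\dots,r\}$ into intervals for each disc. Its *generators* are the $W^i_\beta$. Their Jacobian with respect to the $J_m$ is invertible, because the $y_m$ are distinct. Different blocks have no singular contractions.

By (3), the generator cumulants of level $\le\chi$ determine the cumulants of level $\le\chi$ of all normally ordered products of derivatives of generators. By (3) and (4), the singular parts of a level-$\chi$ generator cumulant along the diagonals involve only level $\chi-1$. Hence:

**(R)** If two free systems have the same generator cumulants below level $\chi\ge1$, then their generator cumulants of level $\chi$ differ by functions holomorphic on $U^n$.

**Lemma 1 (reordering).** *Given a free system and a permutation of the $y_m$ within blocks, there is a unique free system with the permuted classical values and the same generator cumulants. Merging adjacent blocks does not change this system.*

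*Proof.* Permute the indices of $w_{0,1}$ and $w_{0,2}$. By (T), equality of generator cumulants then determines every other function recursively. Each is holomorphic by (R), applied to the given system and to the part of the new system already constructed, extended by zero.

The operator of a merged block is the product of the operators of its parts, so its cumulants are preserved too. The last assertion follows by uniqueness. ∎

The next lemma concerns a formal version of the Liouville reflection operator [ZZ, MO].

**Lemma 2.** *Let $\tilde\kappa$ be obtained by transposing $m$ and $m+1$ on one disc $D$. Put $u=(J_m-J_{m+1})/2$. There is a universal field*
$$\Phi=-\epsilon\log u+\sum_{k\ge2}\hbar^k\Phi_k,\qquad\Phi_k\in\mathbb C[u^{\pm1},\partial u,\partial^2u,\dots],$$
*such that, for $x\in D$ and $\mathbf J$ inserted outside $D$,*
$$\tilde\kappa(J_m(x),\mathbf J)=\kappa((J_{m+1}+\partial\Phi)(x),\mathbf J),\qquad\tilde\kappa(J_{m+1}(x),\mathbf J)=\kappa((J_m-\partial\Phi)(x),\mathbf J).$$

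*Proof.* Let $\beta=\{m,m+1\}$ on $D$ be the only block that is not a singleton. The fields
$$v=\tfrac12(J_m+J_{m+1}),\qquad T=u^2+\epsilon\partial u=v^2-\epsilon\partial v-W^2_\beta\tag{5}$$
lie in $\mathcal W_\beta$, so their cumulants are unchanged. The equation $R_{(-1)}R+\epsilon\partial R=T$ has a unique solution
$$R=-u-\epsilon\,\partial u/u+\sum_{k\ge2}\hbar^kR_k.$$
Here $R_k\in\mathbb C[u^{\pm1},\partial u,\dots]$ is homogeneous of degree $1-k$.

Let $I$ consist of insertions of $T$ in $D$ and of $J$'s outside $D$. We claim that
$$\tilde\kappa(u(x_1),\dots,u(x_j),I)=\kappa(R(x_1),\dots,R(x_j),I).\tag{6}$$
The classical values agree. Insert the quadratic equation for $u$, respectively $R$, at $x_1$ and use (3). This expresses each side of (6), by the same formula, through the cumulant with $T$ at $x_1$ and cumulants of the same kind of lower level. So (6) follows by induction on the level and then on $j$.

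It remains to show that $R_k$ is a total derivative for $k\ge2$. Take the system with arbitrary $y$, with $w_{0,2}=\delta_{mm'}(x-x')^{-2}$, and with all other $w$'s zero. Let $\gamma$ be a circle in $D$ around a smaller disc $D'$.

Since $u_{(0)}T=0$, we have $\oint_\gamma\tilde\kappa(u(x),T,\dots,T)\,dx=0$ for insertions in $D'$. By (6) the same holds for $\kappa(R(x),T,\dots,T)$. As $dT$ is a nonzero multiple of $du$, rule (P) and induction on the level give $\oint_\gamma\kappa(R(x),u,\dots,u)\,dx=0$.

In this system
$$\kappa(R(x),u(x'))=\frac{\hbar^2}2\sum_l\frac{\partial R}{\partial u^{(l)}}(x)\;\partial_x^l(x-x')^{-2}.$$
Its residue in $x$ is $\frac{\hbar^2}2\,\partial(\delta R/\delta u)$, where $\delta/\delta u=\sum_l(-\partial)^l\,\partial/\partial u^{(l)}$. So $\delta R_k/\delta u$ is constant. It has degree $-k$, hence it vanishes. Euler's identity now gives $(1-k)R_k\equiv u\,\delta R_k/\delta u=0$ modulo total derivatives. ∎

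## 3. The refined loop equations

Let $\tilde\Sigma\to C$ be the compact, possibly disconnected, cover whose points over $C\setminus S$ are the orderings $(q_1,\dots,q_r)$ of the fibres of $\pi$. Put $y_m=y(q_m)$. A *frame* is a finite disjoint union of coordinate discs in $C\setminus S$, each with a lift to $\tilde\Sigma$. Define
$$\Omega^m_{0,1}=\omega_{0,1}(q_m),\qquad\Omega_{0,2}^{mm'}=B(q_m,q'_{m'}),\qquad\Omega^m_{1/2,1}=\omega_{1/2,1}(q_m)+\mathfrak b\sum_{l<m}d\log(y_m-y_l).\tag{7}$$
The last expression depends on the coordinate. A change $x=x(t)$ replaces $J_m$ by $x'J_m+(m-1)\epsilon x''/x'$, and so replaces $L$ by $(x')^rL$. Normal ordering causes no correction, because $L$ is multilinear in distinct $J_m$.

Near $c\in S$, call an ordering *adapted* if it lists the sheets according to the chosen order on $\pi^{-1}(c)$. The $e$ sheets tending to a point $a\in\pi^{-1}(c)$ then form a block $\beta$. Set $f_a=0$ if $e=1$. Define $d_i$ and $\nu_a$ by
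$$d_i=\Big\lceil\frac{(i-1)(e-s)}e\Big\rceil,\qquad e\,\nu_a=\operatorname*{Res}_a\Big(\omega_{1/2,1}+\mathfrak b\sum_{l<\min\beta}d\log(y-y_l)\Big)+\frac{\mathfrak b(e-1)(s-e)}2.$$
For $e=1$ these do not involve $s$. Let $\hat W^i_a$ and $\hat L_a$ be $W^i_\beta$ and $L_\beta$ formed from the shifted fields $J_m-f_a-\hbar\nu_a/x$. The shifted fields again form a free system.

**Definition.** A *solution of the refined loop equations* is a symmetric family of meromorphic $n$-differentials $\Omega_{g,n}^{m_1\dots m_n}$ on $\tilde\Sigma^n$, for stable $(g,n)$, which together with (7) satisfies the following.

* **(L0)** On every frame, $w=\Omega/dx_1\cdots dx_n$ is a free system.
* **(L1)** The cumulants $\kappa_g(W^{i_1},\dots,W^{i_n})$ do not depend on the orderings.
* **(L2)** For $(g,n)\ne(0,1)$ and each $a\in\pi^{-1}(S)$, we have $\kappa_g(\hat W^i_a(x),\mathbf J)=O(x^{-d_i})$ as $x\to0$ in an adapted ordering, with $\mathbf J$ in general position.

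The *correlators* are $\omega_{g,n}=\Omega^{1\dots1}_{g,n}$. Lemma 3 shows that they descend to $\Sigma^n$.

The bounds $d_i$ are those of [BBCCN] and have the following meaning. Put $\hat y=y-f_a$ and $\Delta_\beta(q_m)=\prod_{l\in\beta\setminus m}(y_m-y_l)$. For meromorphic germs $h_i(x)$,
$$\sum_{i=1}^e(-1)^ih_i\,\hat y^{\,e-i}\frac{dx}{\Delta_\beta}\ \text{ is regular at }a\iff h_i=O(x^{-d_i})\text{ for all }i.\tag{8}$$
Indeed, the $i$-th term has order $e\operatorname{ord}_xh_i+(i-1)(e-s)+e-1$, and these orders are distinct modulo $e$.

The unstable data satisfy (L1) and (L2). This is immediate for $(0,1)$ and $(0,2)$, using (8). For $(\frac12,1)$, expanding $L_\beta$ to first order in $\hbar$ gives
$$\kappa_{1/2}(L_\beta(\xi))\Big|_{\xi=y_m}\frac{dx}{\Delta_\beta}=-\omega_{1/2,1}(q_m)-\mathfrak b\sum_{l<\min\beta}d\log(y_m-y_l)-\mathfrak b\sum_{l\in\beta\setminus m}\frac{dy_m}{y_m-y_l}.$$
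For $\beta=\{1,\dots,r\}$ this depends only on $q_m$, which gives (L1). For $\hat L_a$, replace $dy_m$ by $d\hat y_m$ and add $\nu_a\,dx/x$. The result has at most a simple pole at $a$, and $\nu_a$ was chosen to cancel its residue. So (L2) follows from (8).

## 4. Proof of Theorem A

Fix $(g,n)$ of level $\chi\ge1$. Assume that the equations are solved at all lower levels. Assume also that the lower $\Omega_{g',n'}^{1m_2\dots m_{n'}}$ with $n'\ge2$ have zero $\mathcal A$-periods in the first variable.

A *local solution* on an open set $V\subset C^n$ is a meromorphic family $\Omega^{m_1\dots m_n}$ over $V$ that satisfies (L0)–(L2) for this $(g,n)$, in each variable. It need not be symmetric.

### 4.1. Properties of local solutions

**Lemma 3.**

(a) *If (L1) holds, the cumulants of the generators of any block structure are unchanged by reordering within blocks. In particular, $\Omega^{1m_2\dots m_n}$ descends to $\Sigma$ in its first variable, and $\omega=\Omega^{1\dots1}$ descends in all variables.*

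(b) *For a local solution, $\Omega^{1m_2\dots m_n}$ has no residues in its first variable.*

(c) *Consider a point of the antidiagonal in $p_1,p_2$ whose image is not in $S$ and differs from the images of the other variables. Near it, $\omega=(\text{holomorphic})+d_1H$, where $H$ is meromorphic and has no residue in $p_2$. Hence $\omega=d_1d_2\Psi$ locally, where $\Psi$ has poles only on the antidiagonal.*

(d) *If local solutions on $V$ exist, they form an affine space over the holomorphic $n$-differentials $\eta$ on the preimage of $V$ in $\Sigma^n$. Such an $\eta$ acts by adding $\eta(q_{m_1},\dots,q_{m_n})$.*

*Proof.* (a) Work on a product $D_1\times\dots\times D_n$ of disjoint discs. Together with the lower levels, $\Omega$ extends to a free system on their union, by symmetry and by zero. By (T), condition (L1) forces its values in the other orderings to be those given by Lemma 1, and that lemma gives the claim. For the descent, use the blocks $\{1\}$ and $\{2,\dots,r\}$.

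(b) Fix the other variables generically, and abbreviate $\Omega^m=\Omega^{mm_2\dots m_n}$. Let $\varpi$ be the form on $\Sigma$ defined by $\Omega^1$. Move the $m$-th sheet to the front by adjacent transpositions. By Lemma 2, $\Omega^m-q_m^*\varpi$ is a sum of terms $\pm d\,\kappa_g(\Phi,\mathbf J)$. The logarithm in $\Phi$ survives undifferentiated only for $(g,n)=(\frac12,1)$, so these primitives are meromorphic. Hence $\Omega^m$ and $q_m^*\varpi$ have the same residue at every point of $\tilde\Sigma$.

Over the image of another variable, use that variable's ordering. All $\Omega^m$ are regular there by (L0), so $\varpi$ has no residue in that fibre.

Over $c\in S$, use an adapted ordering. The sum $\sum_{m\in\beta}\Omega^m$ is regular by (L2) with $i=1$. Its residue is a positive multiple of $\operatorname{Res}_a\varpi$, which therefore vanishes.

(c) Apply Lemma 2 to two orderings that begin with the two sheets in question, in opposite orders. It writes $\omega$ as the sum of $\Omega^{21\dots1}$, which is holomorphic by (L0), and $d_1H$, where $H=\kappa_g(\Phi(x_1),J_1(x_2),\dots)\,dx_2\cdots dx_n$. The singular part of $H$ has the form $\sum_lh_l(x_1)\,\partial_{x_1}^l(x_1-x_2)^{-2}$, so it has no residue in $x_2$.

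(d) By (T), a difference of local solutions satisfies the linearised equations. Evaluating the linearisation of $L(\xi)$ at $\xi=y_m$ shows that (L1) holds exactly when the difference is $\eta(q_{m_1},\dots,q_{m_n})$ for a meromorphic $\eta$. Condition (L0) then says that $\eta$ is holomorphic over $(C\setminus S)^n$. By (8), condition (L2) says that $\eta$ has no poles along the remaining divisors. ∎

Part (d) proves uniqueness, since a holomorphic differential with zero $\mathcal A$-periods vanishes.

### 4.2. The constraints close under commutators

Fix $a\in\pi^{-1}(S)$ and indices $i,j$. By (4), $(\hat W^i_a)_{(k)}\hat W^j_a=\hbar^2C_k$ for $k\ge0$. Here $C_k$ lies in the algebra $\hat{\mathcal W}_a$ generated by the $\hat W_a^l$, and it has weight $i+j-k-1$ and degree $i+j-2$. The singular part of $x'^{\,d_i}x^{d_j}\hat W^i_a(x')\hat W^j_a(x)$ is
$$\hbar^2\sum_{k\ge0}\frac{E_k(x)}{(x'-x)^{k+1}},\qquad E_k=\sum_{l=0}^{d_i}\binom{d_i}l\,x^{d_i+d_j-l}\,C_{k+l}.$$

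**Lemma 4.** *Every cumulant $\kappa_{g'}(E_k(x),\mathbf J)$ of level $<\chi$ is regular at $x=0$.*

*Proof.* If $i=j=1$, the $E_k$ are constants. So we may assume $e\ge2$.

Say that $F\in\hat{\mathcal W}_a$ has *pole order $\le N$* if all $\kappa_{g'}(F(x),\mathbf J)$ of level $<\chi$, including the classical value, are $O(x^{-N})$. These cumulants are single-valued in $x$ by Lemma 3(a). By (P), the bound persists with arbitrary fields in place of $\mathbf J$.

Put $\rho=-s/e$. We claim that an element of weight $h$ and degree $d$ has pole order at most
$$N(h,d)=\begin{cases}0&\text{if }s=e+1,\\ \max(h-1,0)&\text{if }s=1,\\ h+\rho d&\text{if }s<0.\end{cases}$$
This holds for the generators, by (L2) and because $\hat y=O(x^{(s-e)/e})$. It is preserved by $\partial$ and by multiplication by $\hbar$.

We treat products by induction on the weight. Let $F,G$ have positive weights, and let $N_1,N_2$ be the integer parts of their bounds. The left side of (3), multiplied by $x'^{N_1}x^{N_2}$, has poles only on the diagonal near the origin. Its Laurent coefficients along the diagonal are therefore regular at $x=0$. The constant coefficient is the cumulant of
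$$x^{N_1+N_2}\Big(F_{(-1)}G+\sum_{k=0}^{N_1-1}\binom{N_1}{k+1}x^{-k-1}F_{(k)}G\Big).$$
Let $F_{(-1)}G$ have weight $h$ and degree $d$. Then $N_1+N_2\le N(h,d)$. Each $F_{(k)}G$ in the sum has degree $d$ and weight $h-k-1$, and this weight is positive when $s=1$. The induction hypothesis now gives the claim.

For $s=e+1$ the lemma follows at once. For $s=1$ we have $d_i=i-1$, and $C_{k+l}$ has pole order at most $\max(i+j-k-l-2,0)\le d_i+d_j-l$. For $s<0$, each term of $E_k$ has pole order at most
$$1-k+(1+\rho)(i+j-2)-d_i-d_j.$$
This is less than $1$ unless $i=j=1$, because $(i-1)\rho\notin\mathbb Z$ for $2\le i\le e$. Pole orders are integers, so the lemma follows. ∎

### 4.3. Local existence

Let $Z\subset C^n$ be the set of points with at least three coordinates in $S$. It is empty or has codimension three.

**Lemma 5.** *Every point $(c_1,\dots,c_n)\notin Z$ has a neighbourhood that carries a local solution.*

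*Proof.* Let $V$ be a product of small discs about the $c_k$, any two of them equal or disjoint. If $c_k\notin S$, fix an ordering on its disc and take the $J_m$ as generators. If $c_k\in S$, use adapted orderings and the generators $\hat W^i_a$.

We prescribe the $(g,n)$ cumulant $\Theta$ of these generators. If two coordinates, say $c_1$ and $c_2$, are the same point of $S$, put
$$\Theta\big(\hat W_a^i(x_1),\hat W_a^j(x_2),\mathbf J\big)=x_1^{-d_i}x_2^{-d_j}\sum_{k\ge0}\frac{\kappa_g(E_k(x_2),\mathbf J)}{(x_1-x_2)^{k+1}}\tag{9}$$
for each $a$ over that point. In all other cases put $\Theta=0$.

By (T), $\Theta$ determines a meromorphic $\Omega$ in the chosen orderings. Since $L$ is the product of its block operators, the resulting cumulants of $L$ are expressed through $\Theta$ and lower-level generator cumulants. They are therefore single-valued and meromorphic on $V$. Use them and (T) to define $\Omega$ in all other orderings. Then (L1) holds.

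To check (L0), take a frame with the chosen orderings. Compare with the free system on it that has the given lower levels and is zero from level $\chi$ on. By (3), its generator cumulant has the same singular parts as $\Theta$. By (T), $\Omega$ is therefore holomorphic on this frame. For other orderings, the corresponding truncated systems have cumulants of $L$ that differ from these by holomorphic functions, by (R). So $\Omega$ is holomorphic there too.

Finally, by (P) and the lower levels, (L2) is equivalent to the same bound with $\mathbf J$ replaced by the generators of any block structure. For the generators $W^i$, the orderings of those insertions are immaterial, by Lemma 3(a). So it suffices to check the bound for $\Theta$, where it follows from (9) and Lemma 4. ∎

### 4.4. Gluing

Cover $C^n\setminus Z$ by open sets $V$ carrying local solutions, with correlators $\omega_V$. By Lemma 3(d), the differences $\omega_V-\omega_{V'}$ are holomorphic. They define a class in $H^1(\Sigma^n\setminus Z',K^{\boxtimes n})$, where $Z'$ is the preimage of $Z$ and $K$ is the canonical bundle of $\Sigma$.

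Scheja's theorem [S] states that removing an analytic set of codimension $\ge3$ from a complex manifold does not change $H^1$ of a locally free sheaf. So the class lies in
$$H^1(\Sigma^n,K^{\boxtimes n})=\bigoplus_{k=1}^nH^0(K)^{\otimes(k-1)}\otimes H^1(K)\otimes H^0(K)^{\otimes(n-k)}.$$
Its $k$-th component is detected by restriction to generic curves on which only $p_k$ varies. These curves avoid $Z'$. On such a curve the $\omega_V$ form a Mittag-Leffler distribution, whose class in $H^1(K)\cong\mathbb C$ is its total residue. This is zero by Lemma 3(b).

Hence the local solutions can be corrected by holomorphic differentials so that they agree. The glued family extends meromorphically over $Z$ by Levi's extension theorem. Global solutions form an affine space that is stable under permutations of the variables, so averaging gives a symmetric solution.

### 4.5. Normalisation

By Lemma 3(b), the period $\Pi_i=\oint_{\mathcal A_i}\Omega^{1m_2\dots m_n}$ in the first variable does not depend on the representative of $\mathcal A_i$. Near any given point of $C^{n-1}$, choose a representative whose image avoids $S$ and the coordinates of that point.

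The lower levels have zero periods, so (P) gives
$$\oint_{\mathcal A_i}\kappa_g(J_1(x),F_2,\dots,F_n)\,dx=(dF_2\otimes\dots\otimes dF_n)\,\Pi_i.$$
Thus $\Pi_i$ satisfies the linearised equations in the remaining variables. By the proof of Lemma 3(d), it comes from a holomorphic differential $\sum\gamma_{ii_2\dots i_n}\theta_{i_2}\cdots\theta_{i_n}$.

The tensor $\gamma$ is symmetric in its last $n-1$ indices. For symmetry in the first two, we must exchange two period integrals of $\omega$. Choose cycles whose images in $C$ meet transversally. Cut the product of the cycles into small rectangles, with each crossing in the interior of one rectangle.

Fubini's theorem applies on rectangles without a pole. On the others, $\omega=d_1d_2\Psi$ by Lemma 3(c), and both iterated integrals equal the alternating sum of $\Psi$ at the four corners. So $\gamma$ is symmetric.

Subtracting $\sum\gamma_{i_1\dots i_n}\theta_{i_1}\cdots\theta_{i_n}$ gives a symmetric solution with all $\Pi_i=0$. This completes the induction. The location of the poles follows from (L0).

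### 4.6. The recursion

Let $o$ be an ordering, $\beta$ an interval, and $q=q_m$ with $m\in\beta$. Suppress the factors $dx_2\cdots dx_n$. By (T),
$$\kappa_g(L_\beta(\xi),\mathbf J)\Big|_{\xi=y(q)}\frac{dx}{\Delta_\beta(q)}=-\Omega_{g,n}^{mm_2\dots m_n}+N^{o,\beta}(q),\tag{10}$$
where $N^{o,\beta}$ is an explicit finite sum of graphs built from lower levels. Write $N^o$ when $\beta=\{1,\dots,r\}$.

Let $b$ run over the points of $\Sigma$ lying above $S$ or above an insertion of $\mathbf J$. For $q$ near $b$, let $o'$ be any ordering that begins with $q$. Choose $o$ and $\hat N$ as follows.

* If $\pi(b)\in S$, let $o$ be adapted, and let $\hat N$ be the term $N$ of (10) for $\hat L_b$ at $\xi=\hat y(q)$.
* Otherwise, let $o$ be the ordering of the insertion over $\pi(b)$, and put $\hat N=0$.

Lemma 3(a) gives $\Omega^{1m_2\dots}(q)=\Omega^{mm_2\dots}(o)+N^{o'}-N^o$. The difference $\Omega^{mm_2\dots}(o)-\hat N$ is regular at $b$, by (L0) or by (L2) and (8). A residue-free differential with zero $\mathcal A$-periods is recovered from its principal parts, so
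$$\boxed{\ \Omega_{g,n}^{1m_2\dots m_n}(p,\dots)=\sum_b\operatorname*{Res}_{q=b}\Big(\int_b^qB(p,\cdot)\Big)\big(N^{o'}-N^o+\hat N\big)(q).\ }\tag{11}$$
The identity before (11) then gives the other components.

For $\mathfrak b=0$ we have $L(\xi)=\prod_m(\xi-J_m)$. Reordering is then relabelling, so $N^{o'}=N^o$. If also $\omega_{1/2,1}=0$, the remaining term $\hat N$ is the integrand of the Bouchard–Eynard recursion. This proves Theorem A. ∎

## 5. Proof of Theorem B

Consider a Möbius change of $x$ with $\omega_{0,1}$ fixed. The change in $\omega_{1/2,1}$ cancels the change in the last term of $\mathrm{Rec}_{g,n}$. For $(1,1)$ this uses the vanishing of the Schwarzian derivative. So (1) is Möbius invariant, and we may assume that $\infty$ is a branch value. The same computation shows that $T\,dx^2$, with $T$ as in (5), is Möbius invariant.

Apply Theorem A with $S=x(\mathcal R\cup\mathcal P_+)$, putting each point of $\mathcal P_+$ first in its fibre. The curve is admissible, because $s$ is odd and $s\le3$. We show that the resulting correlators satisfy (1), and then prove the remaining assertions.

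**The recursion.** A stable cumulant $\kappa_g(v,\mathbf J)\,dx$ descends to $\mathbb P^1$ in its first variable. It is holomorphic by (L0) and (L2), so it vanishes. Hence $u$ may be replaced by $J_1$ in stable cumulants.

By (7), the unstable one-point cumulants of $u$ are $\omega_{0,1}$ and $\omega_{1/2,1}$. Its two-point function with $u$ or with $J_1$ is $\omega_{0,2}+\frac12dx\,dx'/(x-x')^2$. Expanding $T$ therefore shows that, for $(g,n)\neq(0,1)$, the cumulant $\kappa_g(T,J_1,\dots,J_1)$ equals
$$\mathcal Q_{g,n}=2\omega_{0,1}\omega_{g,n}+\mathrm{Rec}_{g,n}.$$
The only exception is $(0,3)$, where there is an extra term $\frac12\prod_{k=2,3}dx\,dx_k/(x-x_k)^2$. That term is $\sigma$-invariant and vanishes doubly on $\mathcal R$.

By Lemma 3(a), $\mathcal Q_{g,n}$ is $\sigma$-invariant in its first variable. At a point of $\mathcal R$ we have $T=\hat v^2-\epsilon\partial\hat v-\hat W^2$, and $\hat v$ has regular cumulants. So $\mathcal Q_{g,n}/\omega_{0,1}$ is regular on $\mathcal R$, by (L2) and (8). Also, the stable $\omega_{g,n}$ are regular on $\mathcal P_+$, by (L2).

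Substitute $\mathrm{Rec}=\mathcal Q-2\omega_{0,1}\omega_{g,n}$ into the right side of (1). The part of the integrand containing $\mathcal Q$ is $\sigma$-invariant and regular on $\mathcal R$, so it contributes zero. In the other part:

* the pole at $q=p$ contributes $\frac12\omega_{g,n}(p,I)$;
* the pole at $q=\sigma p$ contributes $\frac12\omega_{g,n}(\sigma p,I)$;
* the poles of $\omega_{g,n}$ contribute $\frac12\big(\omega_{g,n}(p,I)-\omega_{g,n}(\sigma p,I)\big)$, since it has no residues and no $\mathcal A$-periods.

This proves (1).

**Poles.** We must exclude poles of stable correlators at the poles of $\omega_{0,1}$. Invariance of $\mathcal Q$ gives
$$\omega_{g,n}(q,I)+\omega_{g,n}(\sigma q,I)=-\frac{\mathrm{Rec}_{g,n}(q,I)-\mathrm{Rec}_{g,n}(\sigma q,I)}{2\omega_{0,1}(q)}.\tag{12}$$
Let $w=x-c$ or $w=1/x$ be the coordinate at the image of a pole of $\omega_{0,1}$. Consider a set $A$ of variables near that fibre, on any sheets. Trivialise differentials in these variables by $d\log w$. Let $\operatorname{ord}_A$ be the order of vanishing under simultaneous scaling of the $w_i$, $i\in A$.

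We show by induction on the level that each stable $\omega_{g,n}$ is regular on this fibre and has $\operatorname{ord}_A\ge0$ for all $A$. The latter bound holds for $\omega_{0,2}$, for $\omega_{1/2,1}$ and for $dx\,dx'/(x-x')^2$. It is preserved by products, by $dx\,d(\,\cdot\,/dx)$, and by restriction to a non-polar diagonal. So it holds for $\mathrm{Rec}_{g,n}$.

At a ramified point, $\omega_{g,n}=(\mathcal Q-\mathrm{Rec})/2\omega_{0,1}$ therefore has at most a simple pole. At an unramified point, the same follows from (12) and regularity on $\mathcal P_+$. There are no residues, so $\omega_{g,n}$ is regular.

By (12), a homogeneous component of $\omega_{g,n}$ of negative degree in $A$ is $\sigma$-odd in each variable of $A$. It has no poles on the diagonals, hence none on the antidiagonals. It also has none on the axes. So it is holomorphic of negative degree, and it vanishes. This completes the induction.

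**The dilaton equation.** Write $\mathcal D\omega_{g,n}$ for the left side of (2). Put $\mathcal E=\mathcal D\omega_{g,n}+\chi\,\omega_{g,n}$, where $\chi=2g-2+n$. We prove $\mathcal E=0$ by induction on $\chi\ge-1$. The case $\chi=-1$ is a direct residue computation.

Let $\chi\ge0$. Multiply $\mathcal Q_{g,n+1}(p,q,I)$ by $\phi(q)$ and sum the residues at its poles in $q$. Call the result $\mathcal D\mathcal Q_{g,n}$. The term containing $dx(p)dx(q)/(x(p)-x(q))^2$ contributes zero, because $\omega_{0,1}$ is odd. In every term of $\mathcal Q_{g,n}$ the levels add up to $\chi-1$. So the induction hypothesis gives
$$2\omega_{0,1}\,\mathcal E=\mathcal D\mathcal Q_{g,n}+(\chi-1)\mathcal Q_{g,n}.$$
Thus $\mathcal E$ is odd in $p$.

When $p$ is near a point where $\omega_{0,1}$ is regular, the residues in $q$ can be written as integrals over fixed contours. The last identity then shows that $\mathcal E$ is regular at such points of $\mathcal R$. The definition of $\mathcal E$ shows that it is regular at such points outside $\mathcal R\cup\sigma I\cup\sigma\mathcal P_+$. By oddness, $\mathcal E$ is regular away from the poles of $\omega_{0,1}$.

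The term $\chi\,\omega_{g,n}$ and the residues at fixed points $q$ are regular at the poles of $\omega_{0,1}$ and have zero $\mathcal A$-periods. It remains to consider the residue at $q=\sigma p$. By the proof of Lemma 3(c) it equals $d_p\operatorname{Res}_{q=\sigma p}\phi(q)H$, which is exact. It also equals
$$\operatorname*{Res}_{q=\sigma p}\big(\phi(q)-\phi(\sigma p)\big)\big(\omega_{g,n+1}(q,p,I)+\omega_{g,n+1}(\sigma q,p,I)\big).$$
Near a pole of $\omega_{0,1}$, the first factor has $\operatorname{ord}_{\{p,q\}}\ge\operatorname{ord}\omega_{0,1}$. By (12), the second has $\operatorname{ord}_{\{p,q\}}\ge-\operatorname{ord}\omega_{0,1}$. So this residue has at most a simple pole in $p$. Being exact, it is regular.

Hence $\mathcal E$ is holomorphic with zero $\mathcal A$-periods, and it vanishes. ∎

## 6. Proof of Theorem C

For $k>0$, put $\mathsf J_k=\hbar k\,\partial/\partial\mathsf p_k$ and $\mathsf J_{-k}=\hbar\,\mathsf p_k$, and set $\mathsf J_0=0$. On vectors $\sum_{k\ge0}f_k\mathsf e_k$ with entries in $\mathbb C((\hbar))[[\mathsf p]]$, define the matrix $\mathcal L_{kl}=\mathsf J_{k-l}-\epsilon k\,\delta_{kl}$. In matrix form, [CDO1, Theorem A] states that
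$$Q(\mathcal L)\sum_{k\ge0}(\mathsf J_{k+1}\tau)\,\mathsf e_k=P(\mathcal L)\,(\tau\,\mathsf e_0).\tag{13}$$

This equation determines $\tau$ from its constant term. Indeed, $\mathcal L$ preserves the grading $\deg\mathsf p_k=\deg\mathsf e_k=k$, and $Q(\mathcal L)=Q(0)+O(\hbar)$ is invertible in each degree. So it suffices to derive (13) for the generating series of our correlators.

The curve is admissible. At finite critical points $s=e+1$, the function $f_a$ is constant, and $\nu_a=0$. If $\delta\neq0$, the point $z=\infty$ has index $|\delta|$ and is a double pole of $\omega_{0,1}$, so $s=-1$. If $\delta=0$, it is unramified and lies over some $x_*\in\mathbb C^*$.

Use the coordinate $\log x$, so that $y=z$, and put $D=\epsilon x\partial_x$. Define $\lambda(x)$ by
$$\lambda\prod_m(z_m-\xi)=\xi Q(\xi)-P(\xi)/x,$$
and set
$$Y=(D+J_2-\xi)\cdots(D+J_r-\xi)\lambda,\qquad M=(D+J_1-\xi)\,Y=\sum_i(D-\xi)^{r-i}(W^i\lambda).$$
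The last equality is obtained by transposing $L$. It shows that the cumulants of $M$ do not depend on the ordering. In the three statements below, estimates hold inside all correlation functions with the other insertions elsewhere.

**(i) $M$ is regular on $\mathbb C^*$.** By (L2), the block operators at finite values of $z$ are regular. If $\delta=0$, the field $J_r$ has a simple pole at $x_*$. But $\lambda$ vanishes there, so $(D+J_r-\xi)\lambda$ is regular.

For the next two statements, suppose first that $\delta\ne0$, and let $w=x^{\pm1}$ be the coordinate below $z=\infty$. At this point $d_i\le i$. The classical value of $\hat W^i$ has pole order $\le i$ for $i<e$, and pole order $e+1$ for $i=e$. So, written in terms of $D$, the block operator is a classical constant times $w^{-1}$ plus an operator with regular coefficients. Transposition and constant shifts of $D$ preserve this form.

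**(ii) As $x\to\infty$, we have $J_1=O(1/x)$ and $Y=-Q(\xi+\epsilon)+O(1/x)$.** The form $\omega_{1/2,1}$ is regular at $z=0$, and near $z=Q_j$ it equals $-\mathfrak b\,dx/x$ plus a regular form. By (7) and (L2), $J_1=O(1/x)$, and the field on the sheet through $Q_j$ is $Q_j-\epsilon+O(1/x)$.

If $\delta\le0$, then $\lambda$ is a constant plus $O(1/x)$. If $\delta>0$, then $\lambda$ is a multiple of $1/x$, and applying the last block operator gives a classical constant plus $O(1/x)$. In both cases the classical limit of $Y$ shows that the constant is $-1$.

**(iii) As $x\to0$, we have $M=-P(\xi+\epsilon)/x+O(1)$.** The field on the sheet through $-P_i$ is $-P_i+O(x)$. If $\delta\ge0$, then $\lambda$ is a constant times $1/x$, plus $O(1)$. If $\delta<0$, the same holds after applying the last block operator. Now use $Dx^{-1}=-\epsilon x^{-1}$, and fix the constant by the classical limit.

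Write $\langle\cdots\rangle$ for the moments associated with $\kappa$. For a field $O(x)$, define
$$|O\rangle=\sum_{n\ge0}\frac1{n!}\sum_{k_i\ge1}\prod_i\frac{\mathsf p_{k_i}}{k_i\hbar}\ \big[x_1^{-k_1}\cdots x_n^{-k_n}\big]\,\big\langle J_1(x_1)\cdots J_1(x_n)\,O(x)\big\rangle,$$
expanding near $z_i=0$ in the region $|x_1|>\dots>|x_n|>|x|$. Then $\mathcal Z=|1\rangle$ has the same exponential form as $\tau$, with the expansion coefficients of the $\omega_{g,n}$ in place of the $F_{g,n}$.

The singular contraction of $J_1(x_i)$ with $J_1(x)$ is $\hbar^2\sum_{k\ge1}k\,x^kx_i^{-k}$. Wick's theorem and (ii) therefore give
$$|M\rangle=\Big(D+\sum_{k\in\mathbb Z}\mathsf J_kx^{-k}-\xi\Big)|Y\rangle.$$
By (i), each coefficient of $|M\rangle$ is holomorphic on $\mathbb C^*$. So its negative powers of $x$ can be read off from (iii).

Identify $\mathsf e_k$ with $x^{-k-1}$, and let $|Y\rangle_-$ be the part of $|Y\rangle$ with negative powers of $x$. Taking negative powers in the last equation and using (ii), we obtain
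$$-P(\xi+\epsilon)\,\mathcal Z\,\mathsf e_0=(\mathcal L-\epsilon-\xi)\,|Y\rangle_--Q(\xi+\epsilon)\sum_{k\ge0}(\mathsf J_{k+1}\mathcal Z)\,\mathsf e_k.$$
This is a polynomial identity in $\xi$. Substitute $\mathcal L-\epsilon$ for $\xi$, acting from the left. The term containing $|Y\rangle_-$ telescopes to zero, and what remains is (13) for $\mathcal Z$. Hence $\mathcal Z=\tau$.

It remains to prove rationality for all weights. The Taylor coefficients in the $z_i$ of the Hurwitz series are regular functions of the parameters $P_i,Q_j\in\mathbb C^*$. Being a ratio of polynomials of degree $\le d$ is a Zariski-closed condition on these parameters, since it asks for a nonzero solution of a linear system in finitely many unknowns. These countably many closed sets cover the generic parameters. So one of them is the whole parameter space. ∎

## References

[AM] T. Arakawa, A. Molev, *Explicit generators in rectangular affine W-algebras of type A*, arXiv:1403.1017, Theorem 2.1 and Corollary 2.2.

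[BBCCN] G. Borot, V. Bouchard, N. K. Chidambaram, T. Creutzig, D. Noshchenko, *Higher Airy structures, W algebras and topological recursion*, arXiv:1812.08738.

[BE] V. Bouchard, B. Eynard, *Think globally, compute locally*, JHEP 02 (2013), 143.

[BO] V. Bouchard, K. Osuga, *$\mathcal N=1$ super topological recursion*, arXiv:2007.13186.

[CD] G. Chapuy, M. Dołęga, *Non-orientable branched coverings, b-Hurwitz numbers, and positivity for multiparametric Jack expansions*, Adv. Math. 409 (2022), 108645.

[CDO1] N. K. Chidambaram, M. Dołęga, K. Osuga, *b-Hurwitz numbers from Whittaker vectors for W-algebras*, arXiv:2401.12814.

[CDO2] N. K. Chidambaram, M. Dołęga, K. Osuga, *$\mathfrak b$-Hurwitz numbers from refined topological recursion*, Math. Ann. 394 (2026), 103.

[CE] L. Chekhov, B. Eynard, *Matrix eigenvalue model: Feynman graph technique for all genera*, JHEP 12 (2006), 026.

[CEM] L. Chekhov, B. Eynard, O. Marchal, *Topological expansion of beta-ensemble model and quantum algebraic geometry in the sectorwise approach*, arXiv:1009.6007.

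[FL] V. A. Fateev, S. L. Lukyanov, *The models of two-dimensional conformal quantum field theory with $Z_n$ symmetry*, Int. J. Mod. Phys. A 3 (1988), 507–520.

[FO] V. Fantini, K. Osuga, *Quantum modularity in refined topological recursion*, arXiv:2609.23864.

[KO] O. Kidwai, K. Osuga, *Quantum curves from refined topological recursion: the genus 0 case*, arXiv:2204.12431.

[KS] M. Kontsevich, Y. Soibelman, *Airy structures and symplectic geometry of topological recursion*, arXiv:1701.09137.

[MO] D. Maulik, A. Okounkov, *Quantum groups and quantum cohomology*, Astérisque 408 (2019).

[O1] K. Osuga, *Refined topological recursion revisited: properties and conjectures*, arXiv:2305.02494.

[O2] K. Osuga, *Deformation and quantisation condition of the $\mathscr Q$-top recursion*, arXiv:2307.02112.

[S] G. Scheja, *Riemannsche Hebbarkeitssätze für Cohomologieklassen*, Math. Ann. 144 (1961), 345–360.

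[ZZ] A. B. Zamolodchikov, Al. B. Zamolodchikov, *Structure constants and conformal bootstrap in Liouville field theory*, arXiv:hep-th/9506136.
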